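\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\l{{\lambda}}
\def\eps{{\varepsilon}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gequ}{\geqslant}
\newcommand{\lequ}{\leqslant}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Littlewood-Richardson rules for Schubert cells]
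{Littlewood-Richardson rules for Schubert cells\\ in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The rules of Littlewood and Richardson and of Stembridge \cite{St}
count the points in a finite intersection of three general Schubert
cells, in a Grassmannian and in a maximal isotropic Grassmannian
respectively. Buch, Kresch, and Tamvakis \cite{BKT} derived both rules
by a single argument. When the intersection has positive dimension,
its Euler characteristic takes the place of the number of points.
These Euler characteristics are the structure constants of the
cohomology ring in the basis of Segre-Schwartz-MacPherson classes of
Schubert cells, and they include all the Schubert structure constants.
In this paper we give counting rules for them which hold in every
dimension, on every flag variety $G/P$.

For finite intersections there has been much recent progress. Lam
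\cite{L} found a counting rule for all flag varieties of type $A$,
Spink and Tewari \cite{ST} obtained a nonnegative formula from
Kostant's harmonic forms, and Hodges and Yin \cite{HY2} proved that
the type $A$ constants lie in the class $\#\mathrm P$. Less is known
in positive dimension. Su \cite{Su} gave a formula with signs, and
Sch\"urmann, Simpson, and Wang \cite{SSW} determined the sign of the
Euler characteristic by a vanishing theorem for perverse sheaves. The
puzzle rules of Knutson and Zinn-Justin \cite{KZ2,KZ3} apply in type
$A$, to flag varieties with few steps and to separated descents. We
know of no earlier positive rule for the Lagrangian and orthogonal
Grassmannians, or for the complete flag varieties.

Our first rule (Theorem \ref{geomthm}) identifies each constant, up to
its sign, with a number of arithmetic progressions in an adjoint
orbit. This number is the degree of an explicit rational self-map of
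an affine space. The second rule (Theorem \ref{latticethm}) is
discrete. It counts lattice points of polynomial bit length which
satisfy explicit inequalities, and these can be checked in polynomial
time. The inequalities involve an auxiliary vector, called a seed.
Nearly every seed serves for all the structure constants of a given
group at once, so the constants lie in $\#\mathrm P/\mathrm{poly}$.
Averaging over all seeds gives a formula which involves no choices.

The use of random reference flags to obtain a $\#\mathrm P$ count is
due to Hodges and Yin \cite{HY1}, who treated finite intersections in
type $A$. In our setting the objects to be counted move in a
noncompact variety, and the main task is to bound their size. We do
this by expressing them as logarithmic derivatives of algebraic
functions.

The statement one would most like is that these constants lie in
$\#\mathrm P$ itself, preferably by a rule in terms of tableaux. We do
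not prove this. Membership in $\#\mathrm P$ would follow from Theorem
\ref{latticethm} if one good seed for each group could be constructed
in polynomial time.

\section{The progression rule for flag varieties}
\label{geomsec}

Let $G$ be a simply connected simple complex algebraic group, and let
$T\subset B\subset P\subsetneq G$ be a maximal torus, a Borel subgroup,
and a parabolic subgroup. Write $P=LU_P$ for the Levi decomposition
with $T\subset L$, let $\fu$ be the Lie algebra of $U_P$, and set
$B_L=B\cap L$ and $X=G/P$. A {\em flag} is a point $F=gB$ of $G/B$.
Its stabilizer has Lie algebra $\fb_F$, with nilradical $\fn_F$. Let
$W^P$ be the set of minimal representatives for $W/W_P$. For $w\in
W^P$, the {\em Schubert cell} $C_w(F)=gBwP/P$ is an affine space of
dimension $\ell(w)$. Let $w^\vee\in W^P$ represent the coset
$w_0wW_P$.

The {\em Segre-Schwartz-MacPherson class} $S_w\in H^*(X,\Z)$ is the
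quotient of the Chern-Schwartz-MacPherson class of $C_{w^\vee}(F)$ by
the total Chern class of $X$. It equals the Schubert class $\sigma_w$
plus terms of higher degree, so the classes $S_w$ form a basis. Fix
$u,v,w\in W^P$ and set
\[
(w_1,w_2,w_3)=(u^\vee,v^\vee,w),\qquad d=\ell(w)-\ell(u)-\ell(v).
\]
For general flags $F_1,F_2,F_3$, the variety
\[
Z=C_{w_1}(F_1)\cap C_{w_2}(F_2)\cap C_{w_3}(F_3)
\]
is empty or smooth of pure dimension $d$. We need only one known
property of the classes $S_w$: {\em the coefficient of $S_w$ in
$S_u\cdot S_v$ is the topological Euler characteristic $\chi(Z)$.}
This follows from the transversality formula of \cite{Sch} and the
duality theorem of \cite{AMSS}; see also \cite{KZ2,SSW}. If $d=0$,
this number is the coefficient of $\sigma_w$ in
$\sigma_u\cdot\sigma_v$.

Let $\kappa$ be the Killing form of $\g$. For a weight $\mu$, define
$H_\mu\in\ft$ by $\kappa(H_\mu,\cdot)=\mu$ on $\ft$. Let $\l$ be the
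sum of the roots of $\fu$, which is a character of $P$, and put
$H=H_\l$. The roots of $L$ vanish on $H$ and the roots of $\fu$ are
positive on $H$. The adjoint orbit $O$ of $H$ is therefore isomorphic
to $G/L$, and it has a projection $x:O\to X$. The fiber over the base
point is the affine space $H+\fu$, on which $U_P$ acts simply
transitively.

We say that $h\in O$ {\em splits $F$ with type $w$} if $h\in\fb_F$ and
$x(h)\in C_w(F)$. A {\em progression} for the flags $F_1,F_2,F_3$ is a
triple $(h_1,h_2,h_3)\in O^3$ such that $h_i$ splits $F_i$ with type
$w_i$ for each $i$, and
\begin{equation}
\label{progeq}
x(h_1)=x(h_2)=x(h_3),\qquad h_1+h_2=2h_3.
\end{equation}
Let $e(u,v;w)$ be the number of progressions for three general flags.

For the Grassmannians of \cite{BKT} this has the following meaning. A
point of $O$ is a subspace $V\in X$ together with a complement $V'$,
which must be isotropic in the Lagrangian and even orthogonal cases.
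It splits a flag when each member of the flag is the sum of its
intersections with $V$ and $V'$. The complements of $V$ form an affine
space. A progression thus consists of a point $V\in Z$ and three
complements, splitting the three flags, such that the third is the
midpoint of the other two.

The next proposition adapts the method used to count critical points
of master functions in \cite{OT,Si,CHKS}.

\begin{prop}
\label{critprop}
For general flags, the scheme of progressions is finite, of length
$(-1)^d\chi(Z)$.
\end{prop}
\begin{proof}
We may assume that $Z$ is nonempty. Let $\eta$ be a highest weight
vector in the irreducible representation with highest weight $\l$. The
orbit $\wh X=G\eta$ is a $\C^*$-bundle over $X$. If $F_i=g_iB$, let
$\Delta_i(y)$ be the coefficient of the extremal vector of weight
$w_i\l$ in $g_i^{-1}y$. On the cone over $C_i=C_{w_i}(F_i)$, this
linear form is nowhere zero and is invariant under $\exp(\fn_{F_i})$.
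It vanishes over $\overline{C_i}\smallsetminus C_i$, because for
$w'<w_i$ all weights which occur in $Bw'\eta$ are higher than
$w_i\l$. In particular,
\[
f=\Delta_1\Delta_2/\Delta_3^2
\]
is an invertible regular function on $Z$.

\begin{fact}
The zero scheme of $df$ is finite, of length $(-1)^d\chi(Z)$.
\end{fact}

Choose a projective resolution of each $\overline{C_i}$ which is an
isomorphism over $C_i$, and in which the complement of $C_i$ is a
simple normal crossing divisor. Let $\wt Z$ be the fiber product of
the three resolutions over $X$. We apply Kleiman's transversality
theorem \cite{Kl} to the resolutions and to all intersections of their
boundary components. It shows that $\wt Z$ is smooth of pure dimension
$d$, and that the three boundaries pull back to divisors $D_1,D_2,D_3$
without common components, whose sum $D=\wt Z\smallsetminus Z$ has
simple normal crossings.

The order of $f$ is positive along each component of $D_1+D_2$ and
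negative along each component of $D_3$. Thus the section $d\log f$ of
$\Omega^1_{\wt Z}(\log D)$ has a nonzero constant residue along every
component of $D$, and cannot vanish at any point of $D$. Its zero
scheme is then a projective subscheme of $Z$. Since $Z$ is an
intersection of affine varieties, it is affine, and the zero scheme is
finite. Its length is the top Chern number of
$\Omega^1_{\wt Z}(\log D)$, which equals $(-1)^d\chi(Z)$ by the
logarithmic Gauss-Bonnet formula \cite{N,Si}.

\begin{fact}
The zero scheme of $df$ is isomorphic to the scheme of progressions.
\end{fact}

The map $\xi\mapsto\xi\eta$ identifies $T_\eta\wh X$ with the quotient
of $\g$ by the kernel of $\l:\fp\to\C$. Since $\fp^\perp=\fu$, the
Killing form identifies $H+\fu$ with the set of covectors at $\eta$
which take the value $1$ on the Euler vector field. By equivariance,
every fiber of $O\to X$ has such a description. At a point over $C_i$,
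the tangent space to the cone over $C_i$ is spanned by the Euler
vector and the image of $\fn_{F_i}$. A covector $h\in O$ therefore
restricts to $d\log\Delta_i$ on this cone if and only if
$h\in\fn_{F_i}^\perp=\fb_{F_i}$.

It follows that the elements which split $F_i$ with type $w_i$ form an
affine bundle $A_i\to C_i$, which is a torsor under the conormal bundle
$N_i^*$ of $C_i$. Consider the map of affine bundles over $Z$ given by
\[
A_1\times_X A_2\times_X A_3\longrightarrow T^*X|_Z,\qquad
(h_1,h_2,h_3)\longmapsto h_1+h_2-2h_3.
\]
Its zero scheme is the scheme of progressions. Because the cells meet
transversally, its linear part embeds $N_1^*\oplus N_2^*\oplus N_3^*$
as a subbundle of $T^*X|_Z$, with quotient $T^*Z$. Hence the zero
scheme projects isomorphically onto the zero scheme of the induced
section of $T^*Z$. This section is
$d\log\Delta_1+d\log\Delta_2-2\,d\log\Delta_3=d\log f$.
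\end{proof}

To remove the multiplicities, we allow the flags to vary. Set
$M=3\dim G/B$, let $\cM$ be the scheme of triples of flags together
with a progression, and let $\pi:\cM\to(G/B)^3$ be the projection.

\begin{thm}
\label{geomthm}
The scheme $\cM$ is a smooth irreducible variety of dimension $M$, and
$\pi$ has degree $e(u,v;w)$. The coefficient of $S_w$ in the product
$S_u\cdot S_v$ is
\[
(-1)^{\ell(w)-\ell(u)-\ell(v)}\,e(u,v;w).
\]
\end{thm}
\begin{proof}
Let $\cA_w$ be the space of pairs $(h,F)$ such that $h$ splits $F$
with type $w$. It is an affine bundle over a $G$-orbit in $X\times
G/B$, and hence smooth. Its fiber over $H\in O$ consists of the flags
in $Pw^{-1}B/B$ which are fixed by the group $\exp(tH)$. As
$t\to-\infty$, this group contracts $Pw^{-1}B/B$ onto $Lw^{-1}B/B$,
which it fixes pointwise. The fiber is therefore $Lw^{-1}B/B$. Since
$w\in W^P$ we have $L\cap w^{-1}Bw=B_L$, and we obtain an isomorphism
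\begin{equation}
\label{orbiteq}
G/B_L\longrightarrow\cA_w,\qquad gB_L\longmapsto(\Ad(g)H,\;gw^{-1}B).
\end{equation}
In particular, $\cA_w\to O$ is a smooth fibration with fiber $L/B_L$.

The triples which satisfy (\ref{progeq}) form a smooth irreducible
variety isomorphic to $O\times_XO$, of dimension $3\dim X$. The scheme
$\cM$ is its inverse image in
$\cA_{w_1}\times\cA_{w_2}\times\cA_{w_3}$. Thus $\cM$ is smooth and
irreducible, of dimension $3\dim X+3\dim L/B_L=M$. By generic
smoothness, the general fiber of $\pi$ is reduced. (It is empty if
$\pi$ is not dominant, and then the degree is zero.) The theorem now
follows from Proposition \ref{critprop}.
\end{proof}

\begin{example}
Let $X=LG(k,2k)$ and suppose that all three cells are open. Then the
complement which splits $F_i$ must be the Lagrangian member $L_i$ of
$F_i$. We ask for the subspaces $V$ such that $L_3$ is the midpoint of
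$L_1$ and $L_2$ among the complements of $V$. In terms of symmetric
matrices, this says that $(V,L_3,L_1,L_2)$ is equivalent to
$(\infty,0,A,-A)$. Inverting the matrices shows that $V$ is the
midpoint of $L_1$ and $L_2$ among the complements of $L_3$. Hence there
is exactly one progression, and $\chi(Z)=(-1)^{k(k+1)/2}$.
\end{example}

\begin{remark}
{\bf 1)} When $d=0$, every point of $Z$ carries exactly one
progression. For Grassmannians and maximal orthogonal Grassmannians,
$e(u,v;w)$ is then the number denoted by $c(\l,\mu;\nu)$ or
$f(\l,\mu;\nu)$ in \cite{BKT}.

\medskip
\noindent {\bf 2)} We did not use the inequality
$(-1)^d\chi(Z)\gequ0$ of \cite{SSW}; it is a consequence of Fact 1.
\end{remark}

\section{The lattice point rule}
\label{latticesec}

We first write $\pi$ in coordinates. Set $n=\dim G$. Choose a
Chevalley basis of $\g$, ordered by decreasing height, and the usual
representatives $\dot w$ of the elements of $W$, which act on this
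basis by integer matrices. Let $U^-$ be the unipotent radical of the
opposite Borel subgroup. Then $\Ad(B)$ is upper triangular and
$\Ad(U^-)$ is lower unitriangular. The Lie algebra of $U^-$ decomposes
as $\fn^-=\fu^-\oplus\fn_L^-$, where $\fn_L^-$ is spanned by the
negative root vectors of $L$.

For $a\in\fu$, let $\gamma(a)$ be the element of $U_P$ with
$\Ad(\gamma(a))H=H+a$. Its matrix is
$\Gamma_0+\Gamma_1+\cdots+\Gamma_{n-1}$, where
\begin{equation}
\label{gammaeq}
\Gamma_0=I,\qquad [\ad H,\Gamma_k]=-(\ad a)\,\Gamma_{k-1},
\end{equation}
and $\Gamma_k$ strictly raises the eigenvalues of $\ad H$ for
$k\gequ1$. Since $\ad H$ is diagonal, these equations are solved entry
by entry. Given a point
\[
z=(y_0,y_1,y_2,y_3,a_1,a_2)\in\fu^-\times(\fn_L^-)^3\times\fu^2=\C^M,
\]
put $a_3=(a_1+a_2)/2$ and
\[
g_i=\exp(y_0)\,\gamma(a_i)\exp(y_i),\qquad
h_i=\Ad(g_i)H,\qquad F_i=g_i\dot w_i^{-1}B.
\]
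By (\ref{orbiteq}), these formulas embed $\C^M$ in $\cM$ as the open
subset where the three points $g_iB$ lie in the big cell $U^-B/B$.

Let $q(z)$ be the product of all leading principal minors of the three
matrices $\Ad(g_i\dot w_i^{-1})$. It is nonzero exactly when the
three flags $F_i$ lie in the big cell. As $\pi$ is $G$-equivariant,
$q$ is not identically zero. Where $q(z)\ne0$, Gaussian elimination
gives unique factorizations
\begin{equation}
\label{gausseq}
g_i=E_i\,b_i\,\dot w_i,\qquad E_i=\exp(s_i),\quad s_i\in\fn^-,\quad
b_i\in B.
\end{equation}
We define $\varphi(z)=(s_1,s_2,s_3)\in\C^M$. By Theorem \ref{geomthm},
the rational map $\varphi$ has degree $e=e(u,v;w)$. We denote its
Jacobian matrix by $J(z)$. For $z\in\Q[\sqrt{-1}]^M$, the values
$q(z)$, $\varphi(z)$, and $J(z)$ can be computed in time polynomial in
$n$ and the bit length of $z$.

Let $|z|$ be the largest modulus of a coordinate of $z$. For
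$R\gequ1$, set
\[
\Omega_R=\{z\in\C^M:\ |z|\lequ R,\ \ |q(z)|\gequ1/R,\ \
|\det J(z)|\gequ1/R\}.
\]
Let $Q\subset\C^M$ be the cube in which all $2M$ real coordinates lie
in $[0,1)$, and let $\eps$ be a power of $1/4$. A {\em seed} is a point
of $Q\cap\eps^2\Z[\sqrt{-1}]^M$, so there are $\eps^{-4M}$ seeds. We
call $z\in\eps\Z[\sqrt{-1}]^M$ an {\em LR point} for the seed $s$ if
\begin{enumerate}
\item[(i)] $z\in\Omega_R$, and
\item[(ii)] every real coordinate of $J(z)^{-1}(s-\varphi(z))$ has
absolute value at most $\eps/2-\eps^{3/2}$.
\end{enumerate}
Let $e_s(u,v;w)$ be the number of LR points for $s$.

\begin{thm}
\label{latticethm}
There are absolute positive integers $c_1$ and $c_2$ such that, for
$R=2^{n^{c_1}}$ and $\eps=4^{-n^{c_2}}$, the following hold for every
group $G$.
\begin{enumerate}
\item[(a)] For every seed $s$ we have $e_s(u,v;w)\lequ e(u,v;w)$.
\item[(b)] For all seeds $s$ except a fraction at most $2^{-n}$, the
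identity
\[
S_u\cdot S_v=\sum_{w\in W^P}(-1)^{\ell(w)-\ell(u)-\ell(v)}\,
e_s(u,v;w)\,S_w
\]
holds for all $P$ and all $u,v\in W^P$ simultaneously.
\item[(c)] We have
$e(u,v;w)=\bigl\lceil\eps^{4M}\sum_s e_s(u,v;w)\bigr\rceil$, where the
sum is over all seeds.
\end{enumerate}
Seeds and LR points have bit length polynomial in $n$, and conditions
{\rm (i)} and {\rm (ii)} can be tested in time polynomial in $n$.
\end{thm}

The last assertion is clear from the definitions. For the others, it
is convenient to write $A\pl A'$, where $A'\gequ1$, if
$A\lequ(2A')^{n^c}$ for a constant $c$ which does not depend on
$G,P,u,v,w$ or on any other parameter. This relation is transitive. We
call a polynomial {\em tame} if its degree is at most $n^c$ and its
coefficients have modulus $\pl1$. The value of a tame polynomial at
$z$ has modulus $\pl1+|z|$. By (\ref{gammaeq}) and Cramer's rule, the
entries of $\Ad(g_i)^{\pm1}$, the polynomial $q$, and the coordinates
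of $q^n\varphi$ are tame. B\'ezout's inequality then gives $e\pl1$.

Theorem \ref{latticethm} rests on the following estimate.

\begin{prop}
\label{sizeprop}
For each $t\gequ2$ there is a number $R\pl t$ with the following
property. For all $s\in Q$ outside a set of volume at most $1/t$, the
fiber $\varphi^{-1}(s)$ consists of $e$ points, and all of them lie in
$\Omega_{R/2}$.
\end{prop}

The degree bounds alone do not imply this. For instance, the birational
map with coordinates $z_1-3,\ z_2-z_1^2,\ z_3-z_2^2,\dots$ has fibers
of doubly exponential size over $Q$. We first deduce the theorem, by
certifying solutions with one step of Newton's method, in the manner
of Smale \cite{Sm}.

\begin{proof}[Proof of Theorem \ref{latticethm}]
The number of quadruples $(P,u,v,w)$ is $\pl1$, as is each constant
$e$. Choose $t\pl1$ which exceeds every $2e$, and also exceeds
$2^{n+1}$ times the number of quadruples. The sets $\Omega_R$ increase
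with $R$, so we may take $R=2^{n^{c_1}}$ in Proposition
\ref{sizeprop}.

Tameness bounds the derivatives of $q$, $\varphi$, $J$, and $\det J$
near $\Omega_R$. Hence there is a number $\Lambda$ with
$1\lequ\Lambda\pl R$ for which the following hold. Every point within
distance $1/\Lambda$ of $\Omega_{R/2}$ lies in $\Omega_R$. Moreover,
if $z\in\Omega_R$ and $|z'-z|\lequ1/\Lambda$, then $q(z')\ne0$ and
\begin{equation}
\label{lipeq}
\|J(z)^{\pm1}\|\lequ\Lambda,\qquad
\|J(z)^{-1}J(z')-I\|\lequ\Lambda\,|z'-z|,
\end{equation}
where $\|\cdot\|$ is the operator norm. Choose $c_2$ so large that
\begin{equation}
\label{epseq}
8M(4R\Lambda)^{2M}\eps^{1/2}\lequ1/t.
\end{equation}
In particular $4\Lambda\eps^2<\eps^{3/2}$. By (\ref{lipeq}), the map
$\varphi$ is injective and has invertible Jacobian on the ball of
radius $\eps$ about any point of $\Omega_R$.

Let $z$ be an LR point for $s$, and put
$\delta=J(z)^{-1}(s-\varphi(z))$. Then $|\delta|\lequ\eps/\sqrt2$. On
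the ball $|\xi|\lequ\eps$, the map
\[
\xi\longmapsto\xi+J(z)^{-1}\bigl(s-\varphi(z+\xi)\bigr)
\]
has Lipschitz constant at most $\Lambda\eps<1/4$, and it sends $0$ to
$\delta$. It therefore preserves the ball and has a fixed point $\xi$,
with $|\xi-\delta|\lequ\Lambda\eps^2<\eps^{3/2}$. By (ii), the point
$z+\xi$ is a nondegenerate solution of $\varphi=s$ in the open cube of
side $\eps$ centered at $z$. These cubes are disjoint for different LR
points. Nondegenerate solutions persist when $s$ is moved to a nearby
general point, so there are at most $e$ of them. This proves (a).

Next, call a point of $\Omega_R$ {\em marginal} if one of its real
coordinates is within $2\eps^{3/2}$ of $\eps(\Z+\frac12)$. The
marginal points have total volume at most $8M(4R)^{2M}\eps^{1/2}$, and
the real Jacobian determinant of $\varphi$ is at most $\Lambda^{2M}$
on $\Omega_R$. By (\ref{epseq}), their image under $\varphi$ has volume
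at most $1/t$. Thus, for all $s'\in Q$ outside a set of volume at most
$2/t$, the fiber $\varphi^{-1}(s')$ consists of $e$ points of
$\Omega_{R/2}$, none of which is marginal.

Given such a point $s'$, round its real coordinates down to obtain a
seed $s$. Let $\zeta\in\varphi^{-1}(s')$, and let $z$ be the nearest
point of $\eps\Z[\sqrt{-1}]^M$. Then $z\in\Omega_R$, and (\ref{lipeq})
gives
\[
\bigl|J(z)^{-1}(s-\varphi(z))-(\zeta-z)\bigr|
\lequ\Lambda|s-s'|+\Lambda\eps^2\lequ3\Lambda\eps^2<\eps^{3/2}.
\]
Since $\zeta$ is not marginal, $z$ is an LR point for $s$. Different
points $\zeta$ give different points $z$, by the injectivity noted
above. Hence $e_s=e$ for all seeds except a fraction at most $2/t$.
Summing the exceptional fractions over all quadruples proves (b). The
average of $e_s$ lies between $e-2e/t$ and $e$, and $2e/t<1$; this
proves (c).
\end{proof}

It remains to prove Proposition \ref{sizeprop}. If $e=0$, then the
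image of $\varphi$ has volume zero and there is nothing to show, so we
assume that $e>0$. Near a point $z$ where $q$ and $\det J$ are nonzero,
we use $s=\varphi(z)$ as a system of local coordinates. For a nonzero
holomorphic function $\Psi$, let $\nabla\Psi(z)$ denote the gradient of
$\log\Psi$ in these coordinates.

\begin{lemma}
\label{loglemma}
Let $\Psi$ be a quotient of tame polynomials, neither of which vanishes
where $q\ne0$. Then
\[
\int_Q\ \sum_{z\in\varphi^{-1}(s)}|\nabla\Psi(z)|\;ds\ \pl\ 1.
\]
\end{lemma}
\begin{proof}
Let $\theta=\arg\Psi$ and let $r$ be one of the $2M$ real coordinates
of $s$. By the Cauchy-Riemann equations, the real and imaginary parts
of the entries of $\nabla\Psi$ are the derivatives
$\partial\theta/\partial r$. It is enough to bound the integral for one
such derivative.

Let $\psi$ be the map to $\R^{2M-1}\times\R/2\pi\Z$ obtained from
$\varphi$ by replacing the coordinate $r$ with $\theta$. Its real
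Jacobian determinant is $\pm\partial\theta/\partial r$ times that of
$\varphi$. Changing variables, we get
\[
\int_Q\ \sum_{z\in\varphi^{-1}(s)}
\Bigl|\frac{\partial\theta}{\partial r}(z)\Bigr|\,ds
=\int_{\varphi^{-1}(Q)}|\det D\psi|.
\]
The image of $\varphi^{-1}(Q)$ under $\psi$ has volume at most $2\pi$.
By the area formula, the right side is at most $2\pi$ times the largest
number of points with $\det D\psi\ne0$ in a fiber of $\psi$. After
clearing denominators, such points are nonsingular solutions of $2M$
real polynomial equations of degree at most $n^c$ in $2M$ variables;
the equation for $\theta=\theta_0$ comes from
$\operatorname{Im}(\exp(-\theta_0\sqrt{-1})\,\Psi)=0$. By B\'ezout's
inequality, their number is $\pl1$.
\end{proof}

We apply the lemma to six functions. Let $2\rho$ be the sum of the
positive roots. Using (\ref{gausseq}), define
\[
\Psi_{i,\mu}(z)=(w_i\mu)(b_i),\qquad i=1,2,3,\quad\mu\in\{\l,2\rho\},
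\]
where $w_i\mu$ is regarded as a character of $B$. This character is a
sum of at most $n$ roots. The value of a root on $b_i$ is a diagonal
entry of $\Ad(b_i)$, and hence a quotient of consecutive leading
principal minors of $\Ad(g_i\dot w_i^{-1})$. Thus Lemma \ref{loglemma}
applies to each $\Psi_{i,\mu}$. The next lemma shows that these six
gradients control the whole progression.

\begin{lemma}
\label{boundlemma}
Suppose that $\varphi(z)\in Q$, that $\det J(z)\ne0$, and that
$|\nabla\Psi_{i,\mu}(z)|\lequ K$ for all six functions, where
$K\gequ1$. Then $|z|\pl K$ and $1/|q(z)|\pl K$.
\end{lemma}
\begin{proof}
Since $\varphi(z)\in Q$, the matrices $\Ad(E_i)^{\pm1}$ have entries of
modulus $\pl1$. The same is true of the unipotent linear map
$ds_i\mapsto E_i^{-1}dE_i$ of $\fn^-$ and of its inverse.

We first bound the elements $h_i$. Write $g_i=kp_i$, where
$k=\exp(y_0)$ and $p_i=\gamma(a_i)\exp(y_i)\in P$. The character $\l$
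takes the value $1$ on $p_i$, and $\Ad(p_i)H=H+a_i$. This gives an
equality of one-forms
\begin{equation}
\label{formone}
\kappa(H,g_i^{-1}dg_i)=\kappa(H+a_i,\,k^{-1}dk).
\end{equation}
On the other hand, (\ref{gausseq}) shows that
$\Ad(E_i^{-1})h_i=\Ad(b_i)w_iH=w_iH+\nu_i$, with $\nu_i$ in the
nilradical $\fn$ of $\fb$. Differentiating (\ref{gausseq}), we obtain
\begin{equation}
\label{formtwo}
\kappa(H,g_i^{-1}dg_i)=\kappa(\nu_i,E_i^{-1}dE_i)+d\log\Psi_{i,\l}.
\end{equation}
Let $(m_1,m_2,m_3)=(1,1,-2)$. Since $\sum m_i(H+a_i)=0$, equations
(\ref{formone}) and (\ref{formtwo}) imply
\[
\sum_{i=1}^3m_i\,\kappa(\nu_i,E_i^{-1}dE_i)
=-\sum_{i=1}^3m_i\,d\log\Psi_{i,\l}.
\]
On the left, only the $i$th term involves $ds_i$. The Killing form
pairs opposite root vectors of the Chevalley basis to nonzero
integers. Comparing the coefficients of $ds_i$ therefore gives
$|\nu_i|\pl K$, and hence $|h_i|\pl K$.

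We next bound the elements $n_i=\exp(y_0)\exp(y_i)\in U^-$. Note that
$g_i\in n_iU_P$. Let $\xi$ be a vector in the Chevalley basis, and move
$z$ by the action of $\exp(\tau\xi)$ on $\cM$. This replaces $g_i$ by
$\exp(\tau\xi)g_i\beta(\tau)$, where $\beta(\tau)\in B_L$ is chosen so
that the product lies in $U^-U_P$. Define $\beta'(\tau)\in B$ by
$\exp(\tau\xi)E_i=E_i(\tau)\beta'(\tau)$. Then
\[
b_i(\tau)=\beta'(\tau)\,b_i\,\dot w_i\beta(\tau)\dot w_i^{-1}.
\]
At $\tau=0$, the torus parts of $\beta'$ and $\beta$ have derivatives
equal to the $\ft$-components of $\Ad(E_i^{-1})\xi$ and of
$-\Ad(n_i^{-1})\xi$, respectively. It follows that
\[
\frac{d}{d\tau}\Big|_{\tau=0}\log\Psi_{i,2\rho}
=\kappa\bigl(\Ad(E_i)w_iH_{2\rho}-\Ad(n_i)H_{2\rho},\ \xi\bigr).
\]
The velocity of $s$ has size $\pl1$, because $E_j^{-1}dE_j/d\tau$ is
the $\fn^-$-component of $\Ad(E_j^{-1})\xi$. So the left side has
modulus $\pl K$. Letting $\xi$ range over the basis, we find that
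$|\Ad(n_i)H_{2\rho}|\pl K$.

The element $H_{2\rho}$ is regular. The recursion (\ref{gammaeq}), with
$H_{2\rho}$ and $U^-$ in place of $H$ and $U_P$, expresses the entries
of $\Ad(n_i)$ as tame polynomials in $\Ad(n_i)H_{2\rho}-H_{2\rho}$.
These entries therefore have modulus $\pl K$. The block diagonal part
of $\Ad(n_i)$, with respect to the eigenspaces of $\ad H$, is
$\Ad(\exp y_i)$. Taking logarithms of unipotent matrices gives
$|y_i|\pl K$, and then $|y_0|\pl K$. Finally
$a_i=\Ad(\exp(-y_0))h_i-H$, so that $|z|\pl K$.

It follows that $\Ad(b_i^{-1})=\Ad(\dot w_ig_i^{-1}E_i)$ has entries of
modulus $\pl K$. The number $1/q(z)$ is a product of at most $3n^2$
diagonal entries of these three matrices, so $1/|q(z)|\pl K$.
\end{proof}

We can now finish the proof of Proposition \ref{sizeprop}. For almost
every $s\in Q$, the fiber $\varphi^{-1}(s)$ consists of $e$ points, and
$\det J\ne0$ at each of them. By Lemma \ref{loglemma} and Markov's
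inequality, there is a number $K\pl t$ such that, outside a set of
volume at most $1/(2t)$, all six gradients are bounded by $K$ on the
entire fiber. Lemma \ref{boundlemma} then provides $R_1\pl t$ such that
$|z|\lequ R_1$ and $|q(z)|\gequ1/R_1$ on these fibers.

The points with $|z|\lequ R_1$ and $|\det J(z)|<2/R$ are mapped by
$\varphi$ to a set of volume at most $(2R_1)^{2M}(2/R)^2$. This is at
most $1/(2t)$ for a suitable $R$ with $2R_1\lequ R\pl t$. Outside the
union of the two exceptional sets, the whole fiber lies in
$\Omega_{R/2}$. This proves Proposition \ref{sizeprop}, and with it
Theorem \ref{latticethm}.

\begin{remark}
{\bf 1)} By Theorem \ref{latticethm} (b), one seed for each group is
enough advice to place the numbers $(-1)^d\chi(Z)$ in
$\#\mathrm P/\mathrm{poly}$, when the rank is given in unary and Weyl
group elements are given by reduced words. Part (c) uses no advice, but
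involves a division by a power of $2$ and a rounding. We have not been
able to exhibit a good seed.

\medskip
\noindent {\bf 2)} Theorem \ref{geomthm} shows that $\chi(Z)\ne0$ if
and only if $\det J$ is not identically zero. Evaluating $\det J$ at a
random integer point decides this in randomized polynomial time. For
$d=0$, a determinantal criterion and a randomized test were given by
Purbhoo \cite{Pu} and by Pak and Robichaux \cite{PR}, respectively.
\end{remark}

\end{document}
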